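\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\lambda}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ens}[3]{\langle\, #1 \mid #2 \mid #3 \,\rangle}

\title[Finite-time law for the open KPZ equation]{The finite-time law of a Brownian polymer on an interval and of the open KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

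\begin{document}

\begin{abstract}
We compute the finite-time distribution of a positive temperature model in the KPZ class with two open boundaries. The model is the O'Connell--Yor polymer on $[0,L]$, with layers that run alternately to the right and to the left and with inverse gamma weights at both ends. For all boundary parameters, its multipoint Laplace transform after $N$ layers is given by an explicit contour integral of Gamma functions and Gaussians. We prove that the polymer converges to the open KPZ equation. The law of that equation at any time, started from a narrow wedge at the boundary, is therefore a limit of these integrals. The proof represents the polymer as the top line of an $N$-line Toda ensemble, with a signed boundary weight built from Bessel functions.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
The open KPZ equation on $[0,L]$ with boundary parameters $u,v\in\R$ is solved by $h=\log\mathcal Z$, where
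\begin{equation}\label{SHE}
\partial_t\mathcal Z=\tfrac12\partial_x^2\mathcal Z+\mathcal Z\xi,\qquad
\partial_x\mathcal Z|_{x=0}=(u-\tfrac12)\mathcal Z,\quad
\partial_x\mathcal Z|_{x=L}=-(v-\tfrac12)\mathcal Z,
\end{equation}
and $\xi$ is space-time white noise \cite{CS,Par}.

Its stationary measure is now well understood. Corwin and Knizel \cite{CK} found the multipoint Laplace transform. Bryc, Kuznetsov, Wang and Weso{\l}owski \cite{BKWW} and Barraquand and Le Doussal \cite{BLD1} inverted it, in terms of Brownian motion killed at an exponential rate. (The parameters in \cite{BKWW} are $\mathsf c=2u$, $\mathsf a=2v$.) Equivalently, the stationary profile is the upper of two Brownian lines with an exponential interaction and suitable weights at their endpoints. Barraquand, Corwin and Yang \cite{BCY} found the same two-layer structure for polymers on a strip; see also \cite{Bar}. Direct treatments of \eqref{SHE} appear in \cite{DGR,SY}.

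All these results describe the system after it has relaxed, and so do the formulas for large-time cumulants derived by physics methods in \cite{BLD2}. Laws at finite time are known for the KPZ equation on the line \cite{ACQ,SS} and on the half-line \cite{IMS}, and for polymers in these geometries \cite{OC,OSZ,BBC}. In finite volume they are known at zero temperature on a ring \cite{Pro,BL,BLL}. The introduction of \cite{BLD2} points out that the distribution of the KPZ equation in finite volume is not known. We are not aware of a finite-time formula for any homogeneous positive temperature polymer between two boundaries.

The obstacle is that the evolution in time has a discrete spectrum, governed by coupled Bethe equations. We avoid it by discretizing time and diagonalizing the evolution in \emph{space}, as in the quantum transfer matrix method for spin chains. For $N$ time layers this evolution is the open Toda chain with $N$ particles, whose spectral resolution is explicit. The work lies in finding the two boundary weights.

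\subsection{Main results}
Fix $L>0$, an integer $T\ge0$, and $N=2T+1$. Let $a,u,v$ be real with $a+u>0$ and $a+v>0$. Let $\beta_k(x)=B_k(x)-ax$, where the $B_k$ are standard Brownian motions. Let $w_k$, $k\geq 0$, have the inverse gamma law
\begin{equation}\label{weights}
\frac1{\Gamma(\theta_k)}w^{-\theta_k}e^{-1/w}\frac{\dd w}{w},\qquad
\theta_k=\begin{cases}a+u,&k\text{ even},\\ a+v,&k\text{ odd}.\end{cases}
\end{equation}
All these variables are independent. For $x\in[0,L]$ put $Z_1(x)=w_0e^{\beta_1(x)}$, and for $k\ge2$ put
\begin{align}
Z_k(x)&=w_{k-1}Z_{k-1}(0)e^{\beta_k(x)}+\int_0^xZ_{k-1}(y)e^{\beta_k(x)-\beta_k(y)}\dd y,&&k\text{ odd},\label{right}\\
Z_k(x)&=w_{k-1}Z_{k-1}(L)e^{\beta_k(L)-\beta_k(x)}+\int_x^LZ_{k-1}(y)e^{\beta_k(y)-\beta_k(x)}\dd y,&&k\text{ even}.\label{left}
\end{align}
This is the polymer of O'Connell and Yor \cite{OY}, confined to an interval. A path starts at $0$, moves right on odd layers and left on even layers, and may pass to the next layer at any point. If it reaches an end of the interval, it collects a weight $w_k$ and must pass to the next layer.

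Given $0=x_0<x_1<\dots<x_d=L$ and $\zeta_1,\dots,\zeta_d>0$, we compute
\begin{equation}\label{Lap}
\mathcal L_N(a;\zeta)=\E\exp\Big(-\sum_{k=1}^{d-1}\zeta_kZ_N(x_k)-\zeta_d\,w_NZ_N(L)\Big).
\end{equation}
These transforms determine the law of the process $Z_N$.

For $\la\in\C^n$ write $\Sigma\la=\sum_i\la_i$ and $\la\cdot\la=\sum_i\la_i^2$, and set
\[
\mathsf s_n(\la)=\frac1{(2\pi\ii)^nn!}\prod_{i\ne j}\frac1{\Gamma(\la_i-\la_j)},\qquad
W_u(\la)=\prod_i\Gamma(u+\la_i)\prod_{i<j}\Gamma(\la_i+\la_j).
\]
Let $\gamma_1>\dots>\gamma_d$ be continuous piecewise linear functions on $\R$, each constant near $+\infty$ and near $-\infty$. Let $\mathcal C_k=\{\gamma_k(r)+\ii r:r\in\R\}$, oriented upwards. We call these contours \emph{admissible} for $a\in\C$ if
\begin{equation}\label{adm}
\begin{gathered}
\gamma_d(r)+\gamma_d(-r)>0\quad(r\in\R),\\
\gamma_d(0)>\max\{-u,-v\},\qquad\gamma_1(-\im a)<-\re a.
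\end{gathered}
\end{equation}
Admissible contours exist for every non-real $a$. If $\max\{0,-u,-v\}<-\re a$, vertical lines can be used. Define
\begin{multline}\label{J}
\mathcal J_N(a;\zeta)=\kappa\int_{\mathcal C_1^N\times\dots\times\mathcal C_d^N}
W_u(\la^1)\prod_{i=1}^N\left(\frac{\Gamma(-a-\la^1_i)}{\Gamma(\la^1_i-a)}\right)^{T}\\
\times\prod_{k=1}^{d-1}\Big(\zeta_k^{\Sigma\la^{k+1}-\Sigma\la^k}\prod_{i,j=1}^N\Gamma(\la^k_i-\la^{k+1}_j)\Big)\\
\times\zeta_d^{\,a-\Sigma\la^d}\,W_v(\la^d)\prod_{i=1}^N\Gamma(\la^d_i-a)
\prod_{k=1}^de^{\frac12(x_k-x_{k-1})\la^k\cdot\la^k}\,\mathsf s_N(\la^k)\,\dd\la^k,
\end{multline}
where
\[
\kappa=\frac{e^{-NLa^2/2}}{[\Gamma(u+a)\Gamma(v+a)]^{T+1}[\Gamma(u-a)\Gamma(v-a)]^{T}}.
\]

\begin{theorem}\label{T1}
For all $u,v\in\R$, the function $a\mapsto\mathcal L_N(a;\zeta)$ extends to an entire function, and
\[
\mathcal L_N(a;\zeta)=\mathcal J_N(a;\zeta)
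\]
for every $a$ that has admissible contours. In particular, if $-\min\{u,v\}<a<0$, the formula holds on any vertical lines with $0<\gamma_d<\dots<\gamma_1<-a$. If $a\geq0$, then $\mathcal L_N(a;\zeta)=\lim_{\eta\to0}\mathcal J_N(a+\ii\eta;\zeta)$.
\end{theorem}

For $d=1$ the theorem gives a single $N$-fold integral:
\begin{multline*}
\E\,e^{-\zeta w_NZ_N(L)}=\kappa\int_{\mathcal C_1^N}\zeta^{a-\Sigma\la}\prod_{i<j}\Gamma(\la_i+\la_j)^2\\
\times\prod_{i=1}^Ne^{L\la_i^2/2}\,\Gamma(u+\la_i)\Gamma(v+\la_i)\frac{\Gamma(-a-\la_i)^T}{\Gamma(\la_i-a)^{T-1}}\;\mathsf s_N(\la)\,\dd\la.
\end{multline*}

\begin{remark}
Formula \eqref{J} is a finite-time counterpart of the dual representation in \cite{BKWW}. The Toda heat kernel with two particles is, up to scaling and a Gaussian factor, the Yakubovich heat kernel used there. The product $\prod_{i,j}\Gamma(\la_i^k-\la_j^{k+1})$ with two variables on each level is the four-Gamma factor in the transition density of the continuous dual Hahn process. Chains of such products were used for the log-gamma polymer without boundaries in \cite{NZ}.
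\end{remark}

\subsection{Application to the open KPZ equation}
Let $p_t(x,y)$ be the heat kernel of $\frac12\partial_x^2$ with the boundary conditions in \eqref{SHE}. The solution of \eqref{SHE} with initial data $\delta_0$ is the $L^2$-convergent series
\begin{equation}\label{chaos}
\mathcal Z(t,x)=\sum_{n\ge0}\int p_{t-s_n}(x,y_n)\cdots p_{s_2-s_1}(y_2,y_1)\,p_{s_1}(y_1,0)\prod_{i=1}^n\xi(\dd s_i,\dd y_i),
\end{equation}
with integrals over $0<s_1<\dots<s_n<t$ and $y_i\in[0,L]$.

\begin{theorem}\label{T2}
Fix $t>0$ and $u,v\in\R$. Put $m=\sqrt{N/t}$ and $a=m+\frac12$. The polymers can be coupled with $\xi$ so that, for every $x\in[0,L]$,
\[
m^{N+1}Z_N(x)\to\mathcal Z(t,x)\quad\text{in probability}
\]
as $N\to\infty$ through odd integers.
\end{theorem}

\begin{corollary}\label{C}
For all $t,L>0$ and $u,v\in\R$, with $m=\sqrt{N/t}$,
\begin{multline*}
\E\exp\Big(-\sum_{k=1}^d\zeta_k\mathcal Z(t,x_k)\Big)\\
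=\lim_{\substack{N\to\infty\\N\text{ odd}}}\mathcal J_N\Big(m+\tfrac12+\tfrac\ii N;\ m^{N+1}\zeta_1,\dots,m^{N+1}\zeta_{d-1},m^{N+2}\zeta_d\Big).
\end{multline*}
\end{corollary}

\begin{proof}
Since $mw_N\to1$ in probability, Theorem \ref{T2} gives this limit with $\mathcal L_N$ at $a=m+\frac12$ in place of $\mathcal J_N$. The laws of $(\beta_1,\dots,\beta_N,w_0,\dots,w_N)$ form an exponential family in $a$, with density proportional to $e^{-aS}$, where
\begin{equation}\label{S}
S=\sum_{k=1}^N\beta_k(L)+\sum_{k=0}^N\log w_k.
\end{equation}
Let $F\in[0,1]$ be the random variable under the expectation in \eqref{Lap}. Then
\[
\mathcal L_N(a+\ii\eta)=\frac{\E[Fe^{-\ii\eta(S-\E S)}]}{\E[e^{-\ii\eta(S-\E S)}]}.
\]
As $\operatorname{Var}S=O(N)$, taking $\eta=1/N$ changes $\mathcal L_N$ by $O(N^{-1/2})$. Now apply Theorem \ref{T1}.
\end{proof}

\begin{remark}
Reversing time in \eqref{chaos} shows that $\sum_k\zeta_k\mathcal Z(t,x_k)$ has the law of the solution at $(t,0)$ started from $\sum_k\zeta_k\delta_{x_k}$. So the corollary also gives the law of the boundary height for such initial data.
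\end{remark}

\begin{remark}
For the polymer, Theorem \ref{T1} is exact at every finite time. For the equation \eqref{SHE}, Corollary \ref{C} is a limit of integrals of growing dimension. We have not reduced this limit to a Fredholm determinant or to an integral of fixed dimension, and we do not carry out its large-scale asymptotics.
\end{remark}

\subsection{Overview of the paper}
In Section \ref{S2} we show how one layer of the polymer adds one line to a Toda ensemble. This rests on an intertwining of O'Connell \cite{OC}. The step requires a linear equation for the boundary weights, which we solve in Section \ref{S3}. At the right end the solution is a product of exponentials, as in the stationary measure. At the left end, where the polymer starts, it is a signed function, and this is the main new ingredient. We prove Theorem \ref{T1} in Section \ref{S4} and Theorem \ref{T2} in Section \ref{S5}. The Appendix states the facts about Whittaker functions that we use.

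\section{Toda ensembles and one layer of the polymer}\label{S2}

Throughout Sections \ref{S2}--\ref{S4} we write $b=-a$. For $y\in\R^n$ let
\[
V(y)=\sum_{j=1}^{n-1}e^{y_{j+1}-y_j}.
\]
We write $e_w(r)=e^{-wr}$ and $(f\otimes F)(r,y)=f(r)F(y)$. Functions on $\R^0$ are constants.

Define the kernels
\begin{align*}
Q(y,z)&=\exp\Big(b(\Sigma y-\Sigma z)-\sum_{j=1}^n\big(e^{z_j-y_j}+e^{y_{j+1}-z_j}\big)\Big),&&y\in\R^{n+1},\ z\in\R^n,\\
D(y,z)&=\exp\Big(-b(\Sigma y-\Sigma z)-\sum_{j=1}^ne^{z_j-y_j}-\sum_{j=1}^{n-1}e^{y_{j+1}-z_j}\Big),&&y,z\in\R^n,
\end{align*}
and $U(y,z)=D(z,y)$. They act on functions by integration in the second variable. Separating one coordinate gives
\begin{align}
Q((r,y),z)&=e^{br}\exp(-e^{z_1-r})\,D(z,y),\label{QD}\\
U(y,(r,z))&=e^{-br}\exp(-e^{y_1-r})\,Q(y,z).\label{UQ}
\end{align}

Let $\Lambda$ be a standard Brownian motion in $\R^n$, indexed by $x\in[0,L]$ and started at $y$ under $\E_y$. For functions $\nu,\varphi$ on $\R^n$ and a functional $\Phi$ on $C[0,L]$, put
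\[
\ens\nu\Phi\varphi=\int_{\R^n}\nu(y)\,\E_y\Big[\Phi(\Lambda_1)\,e^{-\int_0^LV(\Lambda)}\varphi(\Lambda(L))\Big]\dd y.
\]
The reflection $x\mapsto L-x$ exchanges the roles of $\nu$ and $\varphi$.

Let $\beta$ be an independent Brownian motion with drift $b$. For $h\in C[0,L]$ and $r\in\R$, define the random function $h^r$ by
\[
e^{h^r(x)}=e^{r+\beta(x)}+\int_0^xe^{h(s)+\beta(x)-\beta(s)}\dd s.
\]
The next lemma is a form of the intertwining in \cite{OC}. We include a proof.

\begin{lemma}\label{L-int}
For $n\ge1$, $y'\in\R^{n+1}$ and $\Phi,\varphi\ge0$,
\begin{multline*}
\E_{y'}\Big[\Phi(\Lambda'_1)e^{-\int V(\Lambda')}(Q\varphi)(\Lambda'(L))\Big]\\
=e^{b^2L/2}\int_{\R^n}Q(y',z)\,\E_z\Big[\Phi\big(\Lambda_1^{y'_1}\big)e^{-\int V(\Lambda)}\varphi(\Lambda(L))\Big]\dd z,
\end{multline*}
where $\Lambda'$ is a Brownian motion in $\R^{n+1}$.
\end{lemma}

\begin{proof}
Let $q=\log Q$, and let primes denote derivatives in its first argument. Direct differentiation gives the identity of \cite{GKLO},
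\begin{equation}\label{kernel-id}
\tfrac12(\Delta'Q-\Delta Q)(y',z)=\big(V(y')-V(z)+\tfrac12b^2\big)Q(y',z).
\end{equation}
Given $\Lambda$, consider the diffusion started at $y'$ with unit noise and drift $\nabla'q(\cdot,\Lambda(x))$. The drift of each coordinate is a decreasing function of that coordinate and does not involve the others, so there is no explosion. The first coordinate has drift $b+e^{\Lambda_1-\Lambda_1'}$, so it is distributed as $\Lambda_1^{y_1'}$. The density of this diffusion with respect to Wiener measure is
\[
G'=\exp\Big(\int\nabla'q\cdot\dd\Lambda'-\tfrac12\int|\nabla'q|^2\Big).
\]
Similarly, given $\Lambda'$ and $\Lambda(L)$, the diffusion run backwards from $x=L$ with drift $\nabla q(\Lambda'(x),\cdot)$ does not explode. Written with forward It\^o integrals, its density is
\[
G=\exp\Big(-\int\nabla q\cdot\dd\Lambda-\int\Delta q-\tfrac12\int|\nabla q|^2\Big).
\]
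For independent Brownian motions $\Lambda'$ and $\Lambda$, It\^o's formula for $q(\Lambda',\Lambda)$ and \eqref{kernel-id} give
\[
e^{b^2L/2}\,Q(\Lambda'(0),\Lambda(0))\,e^{-\int V(\Lambda)}G'=e^{-\int V(\Lambda')}\,Q(\Lambda'(L),\Lambda(L))\,G.
\]
Multiply by $\Phi(\Lambda_1')\varphi(\Lambda(L))$ and integrate, giving $\Lambda(0)$ Lebesgue measure. The left side yields the right side of the lemma. Wiener measure with a Lebesgue starting point is reversible, and $G$ has mean one given $\Lambda'$ and $\Lambda(L)$. So the right side yields the left side of the lemma.
\end{proof}

Let
\[
P_+\Phi(h)=\int_0^\infty\E\,\Phi\big(h^{h(0)+\log w}\big)\,w^{b-u}e^{-1/w}\frac{\dd w}w,
\]
and let $P_-$ be its mirror image under $x\mapsto L-x$, with $v$ in place of $u$. These are the transition operators of the steps \eqref{right} and \eqref{left} for $\log Z_k$, with the factor $1/\Gamma(\theta_k)$ omitted from \eqref{weights}. They are defined on $\Phi\geq0$ for all real $b,u,v$.

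\begin{lemma}\label{L-step}
For $\Phi\ge0$ and $\nu,\varphi\ge0$ on $\R^n$,
\begin{align}
\ens{e_u\otimes\nu}{\Phi}{Q\varphi}&=e^{b^2L/2}\,\ens{e^{(b-u)y_1}D\nu}{P_+\Phi}{\varphi},\label{step+}\\
\ens{Q\nu}{\Phi}{e_v\otimes\varphi}&=e^{b^2L/2}\,\ens{\nu}{P_-\Phi}{e^{(b-v)y_1}D\varphi}.\label{step-}
\end{align}
Each identity extends to signed $\nu$ if one of its sides is finite for $|\nu|$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L-int} with $y'=(r,y)$, multiply by $e^{-ur}\nu(y)$, and integrate. By \eqref{QD},
\[
\int e^{-ur}\nu(y)Q((r,y),z)\,\dd y=e^{(b-u)r}\exp(-e^{z_1-r})\,D\nu(z).
\]
The substitution $r=z_1+\log w$ gives \eqref{step+}, and \eqref{step-} is its mirror image. The last claim follows by linearity.
\end{proof}

To use \eqref{step+} and \eqref{step-} in turn, the weight produced by one step must be of the form $Q(\cdot)$ required by the other. So we have to solve the equation
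\begin{equation}\label{R}
DG=e^{(w-b)y_1}\,QF
\end{equation}
for $G$ on $\R^{n+1}$, given $F$ on $\R^n$ and $w\in\R$.

\section{The boundary weights}\label{S3}

In this section we assume
\begin{equation}\label{regime}
b>4N,\qquad|u|<\tfrac12,\qquad|v|<\tfrac12.
\end{equation}
In this range the unnormalized measures \eqref{weights} have infinite mass. We return to the probabilistic range by analytic continuation in Section \ref{S4}.

\subsection{The right boundary}
The substitution in the next proof is the one behind the skew Littlewood identity for Whittaker functions \cite{BBC,BCY}.

\begin{lemma}\label{L-refl}
If $(G,F,w)$ satisfies \eqref{R} with absolutely convergent integrals, then so does $(e_w\otimes G,\ e_{-w}\otimes F,\ -w)$.
\end{lemma}

\begin{proof}
Write $y=(y_1,\tilde y)$ and $k(\theta)=\int_\R e^{\theta r}\exp(-e^{r-y_1}-e^{y_2-r})\dd r$. The kernels factorize:
\begin{align*}
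D(e_w\otimes G)(y)&=e^{-by_1}k(b-w)\,DG(\tilde y),\\
Q(e_{-w}\otimes F)(y)&=e^{by_1}k(w-b)\,QF(\tilde y).
\end{align*}
The substitution $r\mapsto y_1+y_2-r$ gives $k(b-w)=e^{(b-w)(y_1+y_2)}k(w-b)$. By assumption $DG(\tilde y)=e^{(w-b)y_2}QF(\tilde y)$. So the first line equals $e^{(-w-b)y_1}$ times the second.
\end{proof}

Let $\alpha_\ell=(e_v\otimes e_{-v})^{\otimes\ell}$, a function on $\R^{2\ell}$, with $\alpha_0=1$. In one variable we have $De_{-v}=\Gamma(b+v)e^{vy}$ and $Q1=e^{by}$. Applying Lemma \ref{L-refl} $2\ell$ times, we obtain
\begin{equation}\label{alpha}
D(e_{-v}\otimes\alpha_\ell)=\Gamma(b+v)\,e^{(v-b)y_1}\,Q\alpha_\ell,\qquad\ell\ge0.
\end{equation}

\subsection{The left boundary}
For general $F$ we solve \eqref{R} by successive inversions of Laplace transforms. Let $n\ge1$, $y\in\R^{n+1}$ and $z\in\R^n$. In this subsection write $Y_j=e^{y_j}$, $Z_j=e^{z_j}$, $Z_{n+1}=0$ and $\varkappa_j=1/Z_j-1/Y_j$. For $|w|<\frac12$ define
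\begin{multline*}
M_w(y,z)=\frac{(Y_1-Z_1)^{w-1/2}\,Y_{n+1}^{1/2}}{\Gamma(b+w)}\\
\times\prod_{j=1}^n\Big(\frac{Y_j}{Z_j}\Big)^{1/2}J_{2b-1}\Big(2\sqrt{\varkappa_j(Y_{j+1}-Z_{j+1})}\Big)
\end{multline*}
if $Y_j>Z_j$ for all $j\le n$, and $M_w(y,z)=0$ otherwise. Here $J$ is the Bessel function of the first kind.

\begin{lemma}\label{L-M}
\begin{enumerate}
\item[(i)] If $c\in[1,\infty)^{n+1}$ and $c_{n+1}<b$, then
\[
\int|M_w(y,z)|e^{-c\cdot y}\dd y\le Ce^{-c'\cdot z},
\]
where $c'\in[1,\infty)^n$ and $\Sigma c'=\Sigma c-w$.
\item[(ii)] $\int D(y',y)M_w(y,z)\,\dd y=e^{(w-b)y'_1}Q(y',z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use $|J_{2b-1}(2\sqrt p)|\le\min\{1,p^{b-1/2}\}$. Bound the first $n-1$ Bessel factors by $1$ and the last by $\min\{1,(Y_{n+1}/Z_n)^{b-1/2}\}$. The integral then factorizes. The variable $y_1$ contributes $CZ_1^{w-1/2-c_1}$, the variable $y_j$ with $2\le j\le n$ contributes $CZ_j^{-c_j}$, and $y_{n+1}$ contributes $CZ_n^{1/2-c_{n+1}}$.

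(ii) Let $X_j=e^{y_j'}$. For fixed $y'$, the kernel $D(y',y)$ is bounded by a multiple of $e^{-\Sigma y}$, so the integral converges absolutely by (i). Since $\varkappa_j=(Y_j-Z_j)/(Y_jZ_j)$, we can rewrite $M_w\prod_{j\le n+1}Y_j^{b-1}\prod_{j\le n}Z_j^{b}$ as
\[
\frac{(Y_1-Z_1)^{b+w-1}}{\Gamma(b+w)}\prod_{j=1}^n\Big(\frac{Y_{j+1}-Z_{j+1}}{\varkappa_j}\Big)^{b-1/2}J_{2b-1}\Big(2\sqrt{\varkappa_j(Y_{j+1}-Z_{j+1})}\Big).
\]
We must show that the integral of this function against
\[
\exp\Big(-\sum_{j=1}^{n+1}\frac{Y_j}{X_j}-\sum_{j=1}^n\frac{X_{j+1}}{Y_j}\Big)\dd Y_1\cdots\dd Y_{n+1}
\]
equals
\[
X_1^{b+w}\prod_{j=1}^nX_{j+1}^{2b}\exp\Big(-\frac{Z_j}{X_j}-\frac{X_{j+1}}{Z_j}\Big).
\]
Integrate in the order $Y_{n+1},Y_n,\dots,Y_2$, using the classical formula
\[
\int_0^\infty e^{-r/X}(r/\varkappa)^{b-1/2}J_{2b-1}(2\sqrt{\varkappa r})\,\dd r=X^{2b}e^{-\varkappa X}.
\]
The integral over $Y_{j+1}$ gives $X_{j+1}^{2b}e^{-Z_{j+1}/X_{j+1}}e^{-\varkappa_jX_{j+1}}$. Its last factor combines with $e^{-X_{j+1}/Y_j}$ into $e^{-X_{j+1}/Z_j}$, which does not depend on $Y_j$, so the next integral has the same form. Finally, the integral over $Y_1$ gives $X_1^{b+w}e^{-Z_1/X_1}$.
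\end{proof}

Put $u_n=(-1)^{n-1}u$. Define functions $\sigma_\ell$ on $\R^{\ell+1}$ by
\[
\sigma_0(y)=e^{-uy}\exp(-e^{-y}),\qquad\sigma_\ell=M_{u_\ell}\sigma_{\ell-1}.
\]
For $0\le\ell<n\le N$ define a function on $\R^n$ by
\[
\nu_\ell^n=e_{u_n}\otimes e_{u_{n-1}}\otimes\dots\otimes e_{u_{\ell+2}}\otimes\sigma_\ell,
\]
so that $\nu_\ell^{\ell+1}=\sigma_\ell$. Let
\[
\chi(y)=\prod_{j=1}^{n-1}(1+e^{y_{j+1}-y_j})^{-1}.
\]

\begin{lemma}\label{L-fin}
Let $c\in[1,\infty)^n$ with $\Sigma c\le3N$. Then
\[
\int|\nu_\ell^n(y)|\,e^{-c\cdot y}\chi(y)^b\dd y<\infty.
\]
If $n=\ell+1$, the factor $\chi^b$ may be omitted.
\end{lemma}

\begin{proof}
Suppose $n>\ell+1$. Since $0<c_1+u_n<b$,
\[
\int e^{-(c_1+u_n)y_1}(1+e^{y_2-y_1})^{-b}\dd y_1=Ce^{-(c_1+u_n)y_2}.
\]
This lowers $n$ by one and replaces $c_2$ by $c_1+c_2+u_n\ge1$. When $n=\ell+1$ is reached, drop $\chi^b$ and apply Lemma \ref{L-M}(i) $\ell$ times. Each of these $n-1$ operations increases $\Sigma c$ by at most $\frac12$, so all exponents stay in $[1,b)$. We end with $\int\sigma_0(y)e^{-cy}\dd y=\Gamma(u+c)<\infty$.
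\end{proof}

In particular the $\sigma_\ell$ are defined almost everywhere. Let $\psi_\la$ be the Whittaker function \eqref{psi}.

\begin{proposition}\label{P-nu}
For $1\le\ell<n\le N$,
\begin{equation}\label{nu}
D\nu_\ell^n=e^{(u_{n-1}-b)y_1}\,Q\nu_{\ell-1}^{n-1}.
\end{equation}
If all $\la_i$ have the same real part $c\in[2,3]$, then $\int|\nu_T^N|\,\psi_{\re\la}<\infty$ and
\begin{equation}\label{nuhat}
\int_{\R^N}\nu_T^N(y)\psi_\la(y)\,\dd y=\frac{W_u(\la)}{\Gamma(b+u)^T}\prod_{i=1}^N\Big(\frac{\Gamma(b-\la_i)}{\Gamma(b+\la_i)}\Big)^T.
\end{equation}
\end{proposition}

\begin{proof}
For $n=\ell+1$, \eqref{nu} follows from Lemma \ref{L-M}(ii). Fubini's theorem applies by Lemma \ref{L-M}(i) and Lemma \ref{L-fin}. Lemma \ref{L-refl} with $w=u_{n-1}=u_{n+1}$ passes from $n$ to $n+1$.

Now take $n=N$, so that $u_{N-1}=-u$ and $\nu_{\ell-1}^N=e_u\otimes\nu_{\ell-1}^{N-1}$. By \eqref{UQ},
\[
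U(e_u\otimes F)=\Gamma(b+u)e^{-(b+u)y_1}QF.
\]
Hence \eqref{nu} becomes
\begin{equation}\label{DU}
\Gamma(b+u)\,D\nu_\ell^N=U\nu_{\ell-1}^N,\qquad1\le\ell\le T.
\end{equation}
By \eqref{psibound}, $\psi_{\re\la}(y)\le Ce^{-c\Sigma y+y_1-y_N}\chi(y)^b$. So $\int|\nu_\ell^N|\psi_{\re\la}<\infty$ for all $\ell\le T$, by Lemma \ref{L-fin}. We may therefore integrate \eqref{DU} against $\psi_\la$ and use \eqref{Baxter} on both sides:
\[
\Gamma(b+u)\prod_i\Gamma(b+\la_i)\int\nu_\ell^N\psi_\la=\prod_i\Gamma(b-\la_i)\int\nu_{\ell-1}^N\psi_\la.
\]
Finally, $\int\nu_0^N\psi_\la=W_u(\la)$ by \eqref{BF}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

Let $\mathsf I_n$ denote integration over $\beta_1,\dots,\beta_n$ and $w_0,\dots,w_{n-1}$, with the factors $1/\Gamma(\theta_k)$ omitted from \eqref{weights}.

\subsection{The polymer as a top line}
We keep assumption \eqref{regime} and put $\rho=b+2N$. Call a measurable $\Phi\ge0$ \emph{tame} if, for some $C$,
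\[
\Phi(h)\le C\exp\big(-\rho h(0)+C\osc h\big),
\]
where $\osc h=\max h-\min h$. It makes no difference if $h(0)$ is replaced by $h(L)$ here.

If $\Phi$ is tame, so are $P_\pm\Phi$. Indeed, for $r=h(0)+\log w$ we have $h^r(0)=r$ and
\[
\osc h^r\le\osc h+2\osc\beta+\log(1+L/w),
\]
and $w^{b-u-\rho-1}(1+L/w)^Ce^{-1/w}$ is integrable. The case of $P_-$ is symmetric.

\begin{proposition}\label{P-top}
Let $\Phi$ be tame and $n=2\ell+1\le N$. Then $\ens{|\nu_\ell^n|}{\Phi}{Q\alpha_\ell}<\infty$ and
\[
\mathsf I_n\big[\Phi(\log Z_n)\big]=e^{-nb^2L/2}\,\Gamma(b+v)^{-\ell}\,\ens{\nu_\ell^n}{\Phi}{Q\alpha_\ell}.
\]
\end{proposition}

\begin{proof}
We first prove finiteness. Dropping the terms $e^{z_j-y_j}$ from the exponent of $Q$ gives
\[
Q\alpha_\ell(y)\le Ce^{by_1}\alpha_\ell(y_2,\dots,y_n).
\]
Write $\Lambda=y+\Lambda^0$ and $A_j=\int_0^Le^{\Lambda^0_{j+1}-\Lambda^0_j}$. For every $p>0$,
\[
e^{-\int V(\Lambda)}\le C\chi(y)^p\prod_j(1+1/A_j)^p.
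\]
The variables $1/A_j$ and $e^{\osc\Lambda_j^0}$ have all moments, so
\[
\E_y\Big[\Phi(\Lambda_1)e^{-\int V(\Lambda)}Q\alpha_\ell(\Lambda(L))\Big]\le Ce^{-2Ny_1}\alpha_\ell(y_2,\dots,y_n)\chi(y)^p.
\]
Since $e^{-y_1}\le e^{-y_j}/\chi(y)$, for large $p$ the right side is at most $Ce^{-c\cdot y}\chi(y)^b$, with $c_1=2N-2(n-1)$ and $c_j=2\pm v$ for $j\ge2$. Lemma \ref{L-fin} applies.

We prove the identity by induction on $\ell$. For $\ell=0$, the Cameron--Martin formula and the substitution $w=e^y$ give
\[
\ens{\sigma_0}{\Phi}{e^{by}}=e^{b^2L/2}\int_0^\infty\E\,\Phi(\log w+\beta)\,w^{b-u}e^{-1/w}\frac{\dd w}w,
\]
as required. For $\ell\ge1$ we have $\nu_\ell^n=e_u\otimes\nu_\ell^{n-1}$ and $u_{n-2}=u$. By \eqref{step+} and \eqref{nu},
\[
\ens{\nu_\ell^n}{\Phi}{Q\alpha_\ell}=e^{b^2L/2}\ens{Q\nu_{\ell-1}^{n-2}}{P_+\Phi}{\alpha_\ell}.
\]
Since $\alpha_\ell=e_v\otimes(e_{-v}\otimes\alpha_{\ell-1})$, \eqref{step-} and \eqref{alpha} show that this equals
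\[
e^{b^2L}\,\Gamma(b+v)\,\ens{\nu_{\ell-1}^{n-2}}{P_-P_+\Phi}{Q\alpha_{\ell-1}}.
\]
The two uses of Lemma \ref{L-step} with signed weights are justified by the finiteness proved above, for $(n,\Phi)$ and for $(n-2,P_-P_+\Phi)$. To finish, note that $\mathsf I_n[\Phi(\log Z_n)]=\mathsf I_{n-2}[P_-P_+\Phi(\log Z_{n-2})]$.
\end{proof}

\subsection{The contour integral}
Take
\[
\Phi(h)=\exp\Big(-\sum_{k<d}\zeta_ke^{h(x_k)}\Big)f(h(L)),\qquad
f(r)=\int_0^\infty w^{b-v}e^{-1/w-\zeta_dwe^r}\frac{\dd w}w.
\]
This functional is tame, because $e^{-s}\le Cs^{-\rho}$ gives $f(r)\le Ce^{-\rho r}$. Put
\[
I(a,u,v)=\mathsf I_N[\Phi(\log Z_N)].
\]
When $a+u>0$ and $a+v>0$, we have
\begin{equation}\label{IL}
I(a,u,v)=[\Gamma(a+u)\Gamma(a+v)]^{T+1}\mathcal L_N(a;\zeta).
\end{equation}

We absorb $f$ into the right weight, $\varphi(y)=f(y_1)Q\alpha_T(y)$. Let $g(r)=e^{vr}\exp(-\zeta_de^r)$. By \eqref{UQ} and the substitution $e^r=1/(\zeta_dw)$,
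\[
U(g\otimes\alpha_T)=\zeta_d^{\,b-v}\varphi.
\]
In the variables $z_j=-y_{N+1-j}-\log\zeta_d$, the function $g\otimes\alpha_T$ is $\zeta_d^{-v}$ times the weight in \eqref{BF}, with $v$ in place of $u$. So \eqref{Baxter}, \eqref{sym} and \eqref{BF} give, for $\re\la_i>\frac12$,
\begin{equation}\label{phihat}
\int_{\R^N}\psi_{-\la}(y)\varphi(y)\,\dd y=\zeta_d^{-b-\Sigma\la}\,W_v(\la)\prod_i\Gamma(b+\la_i).
\end{equation}

Let $K_x$ be the Toda heat kernel \eqref{heat}. By the Markov property,
\begin{multline*}
\ens{\nu_T^N}{\Phi}{Q\alpha_T}=\int\nu_T^N(y^0)\prod_{k=1}^dK_{x_k-x_{k-1}}(y^{k-1},y^k)\\
\times\prod_{k=1}^{d-1}\exp(-\zeta_ke^{y^k_1})\;\varphi(y^d)\,\dd y^0\cdots\dd y^d.
\end{multline*}
Choose $2\le c_d<\dots<c_1\le3$, and write the $k$-th kernel as the integral \eqref{heat} over $\re\la^k_i=c_k$. Then integrate over $y^0$ by \eqref{nuhat}, over $y^1,\dots,y^{d-1}$ by \eqref{Stade}, and over $y^d$ by \eqref{phihat}.

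Fubini's theorem applies for three reasons: $|\psi_\la|\le\psi_{\re\la}$, each of these integrals converges absolutely at real parameters, and the Gaussian factors dominate $\mathsf s_N$. With Proposition \ref{P-top} we obtain
\begin{equation}\label{IJ}
I(a,u,v)=\frac{e^{-NLa^2/2}}{[\Gamma(u-a)\Gamma(v-a)]^T}\;\widetilde{\mathcal J}(a,u,v),
\end{equation}
where $\widetilde{\mathcal J}$ is the integral in \eqref{J} without the factor $\kappa$. So far \eqref{IJ} is proved under \eqref{regime}.

\subsection{Analytic continuation}
The function $I$ is entire on $\C^3$. To see this, let $F$ be the integrand in \eqref{Lap} and $S$ as in \eqref{S}. Then $I$ is the integral of
\[
F\,\exp\Big(-aS-u\sum_{k\text{ even}}\log w_k-v\sum_{k\text{ odd}}\log w_k-\tfrac12NLa^2\Big)
\]
with respect to driftless Wiener measures for the $\beta_k$ and the measures $e^{-1/w_k}\dd w_k/w_k$. Keeping only the boundary terms in \eqref{right} and \eqref{left} shows that $w_NZ_N(L)\ge e^S$. Hence $F\le C_pe^{-pS}$ for every $p>0$, and the integral converges locally uniformly in $(a,u,v)$. By \eqref{IL}, $\mathcal L_N$ extends to an entire function of $a$.

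Consider the convex domain $\max\{0,-\re u,-\re v\}<-\re a$ in $\C^3$. On it, evaluate $\widetilde{\mathcal J}$ on vertical lines with
\[
\max\{0,-\re u,-\re v\}<c_d<\dots<c_1<-\re a.
\]
By Cauchy's theorem the result does not depend on the lines, and it is holomorphic. Since \eqref{regime} is an open subset of $\R^3$ contained in this domain, \eqref{IJ} holds on the whole domain.

Finally fix real $u,v$. On admissible contours, every Gamma function in the numerator of \eqref{J} has an argument with positive real part whenever that argument is real. For $\Gamma(\la_i^d-a)$ this follows from
\[
\gamma_d(\im a)>-\gamma_d(-\im a)\geq-\gamma_1(-\im a)>\re a,
\]
and for the other factors it is immediate from \eqref{adm} and the ordering of the $\gamma_k$. So the integrand has no singularities on admissible contours.

The admissible tuples $(\gamma_1,\dots,\gamma_d)$ form a convex set, and the integrand has Gaussian decay. Hence $\widetilde{\mathcal J}$ does not depend on the choice of admissible contours. Admissibility is an open condition in $a$, so $\widetilde{\mathcal J}$ is holomorphic in each of the half-planes $\pm\im a>0$. It agrees with the integral over vertical lines when $\re a$ is very negative. Thus \eqref{IJ} holds for all non-real $a$, and \eqref{IL} completes the proof. \qed

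\section{Proof of Theorem \ref{T2}}\label{S5}

We use the method of chaos expansions, as in \cite{AKQ,Nica}. Put $A=u-\frac12$ and $A'=v-\frac12$. Throughout, $m$ is large and constants depend only on $t,L,u,v$. We couple the polymer with $\xi$ by
\[
B_k(x)=m\,\xi\big(((k-1)m^{-2},km^{-2}]\times[0,x]\big).
\]

Let $r(x,y)=me^{-m(x-y)}1_{y\le x}$. Define
\begin{align*}
r_k(x,y)&=r(x,y),&\mu_k&=\dd y+\delta_0/(m+A),&\partial_k&=0,&&k\text{ odd},\\
r_k(x,y)&=r(y,x),&\mu_k&=\dd y+\delta_L/(m+A'),&\partial_k&=L,&&k\text{ even}.
\end{align*}
The mass of the atom of $\mu_k$ is $\E w_{k-1}$, and $\operatorname{Var}w_k\le Cm^{-3}$. Let $R_kf=\int r_k(\cdot,y)f(y)\mu_k(\dd y)$. For $k\le l$, let $p_{l,k}$ be the kernel of $R_l\cdots R_k$ with respect to $\mu_k$. Put $\hat\mu=\dd y+(\delta_0+\delta_L)/m$.

\subsection{The mean kernels}

\begin{lemma}\label{L-heat}
Let $1\le k\le l\le N$ and $\tau=(l-k+1)/m^2$. Then $p_{l,k}\le C\tau^{-1/2}$, and the integral of $p_{l,k}$ against $\hat\mu$ in either variable is at most $C$. For each $\delta>0$, we have $p_{l,k}(x,y)-p_\tau(x,y)\to0$ uniformly in $x,y\in[0,L]$ and $\tau\ge\delta$.
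\end{lemma}

\begin{proof}
For continuous $f$, the function $g=R_2R_1f$ solves $g-m^{-2}g''=f$, with
\[
g'(L)=-A'g(L),\qquad g(0)-\frac{g'(0)}m=\frac{m}{m+A}f(0).
\]
An integration by parts shows that $R_2R_1=(1+m^{-2}\mathcal A_m)^{-1}$. Here $\mathcal A_m$ is the self-adjoint operator on $L^2(\mu_1)$ associated with the form
\[
\mathcal E_m(f)=\int_0^L(f')^2+\frac{mA}{m+A}f(0)^2+A'f(L)^2,\qquad f\in H^1[0,L].
\]
These forms are bounded below uniformly in $m$. For $0<\tau\le t$, the Sobolev inequality gives
\[
\|f\|_\infty^2\le C\tau^{1/2}\mathcal E_m(f)+C'\tau^{-1/2}\|f\|^2_{L^2(\mu_1)}.
\]
Let $g_n$ be the kernel of $(R_2R_1)^n$, where $n\ge1$ and $\tau=2n/m^2\le t$. Since $\theta(1+\theta/m^2)^{-n}\le m^2/n$ for $\theta\ge0$, the spectral theorem yields
\[
g_n\le\|(R_2R_1)^{n/2}\|^2_{2\to\infty}\le C\tau^{-1/2}.
\]

The forms $\mathcal E_m$ and the norms of $L^2(\mu_1)$ converge, uniformly on bounded subsets of $H^1$, to those of the Robin Laplacian. By the min-max principle each eigenvalue $\theta_j$ of $\mathcal A_m$ converges. The limiting eigenvalues are simple, so by compactness each eigenfunction converges uniformly, up to sign. For $\tau\ge\delta$, the part of the eigenfunction expansion of $g_n$ beyond index $j$ is at most $C_\delta(1+\theta_j/m^2)^{-n/2}$. Hence $g_n-p_\tau\to0$ uniformly for $\tau\geq\delta$.

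The principal eigenfunction converges to a strictly positive function. Applying $(R_2R_1)^n$ to it shows that $\int g_n(x,y)\mu_1(\dd y)\le C$. The kernel $g_n$ is symmetric, so the same holds in the other variable.

Each $p_{l,k}$ is some $g_n$ with at most one factor $r$ on each side, or a product of at most two factors $r$. We have $r\le m$, and the integrals of $r$ against $\hat\mu$ are bounded. The measures $r_k(x,y)\mu_k(\dd y)$ have mass $1+O(1/m)$ and concentrate at $x$, uniformly in $x$. The lemma follows.
\end{proof}

\subsection{The chaos expansion}
Let $Y_k=m^kZ_k/w_0$. Since $mw_0\to1$ in probability, it suffices to show that $Y_N(x)\to\mathcal Z(t,x)$ in $L^2$.

For odd $k\ge3$, It\^o's formula in the variable $x$ turns \eqref{right} into
\[
\dd Y_k=m(Y_{k-1}-Y_k)\dd x+Y_k\,\dd B_k,\qquad Y_k(0)=mw_{k-1}Y_{k-1}(0).
\]
Even layers satisfy the mirror image, with It\^o integrals taken from right to left. Solving these equations and iterating over layers, we get
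\begin{multline}\label{Duh}
Y_l(x)=p_{l,1}(x,0)+\sum_{k=1}^l\frac1m\int_0^Lp_{l,k}(x,y)Y_k(y)\,\dd B_k(y)\\
+\sum_{k=2}^lp_{l,k}(x,\partial_k)\,Y_{k-1}(\partial_k)\,(w_{k-1}-\E w_{k-1}).
\end{multline}
Reveal the randomness layer by layer: first $w_{k-1}$, then $B_k$ in the direction of travel. The random terms in \eqref{Duh} are martingale increments in this filtration.

Repeated substitution of \eqref{Duh} into itself therefore produces orthogonal terms. A term of order $n$ has $n$ insertions, in layers $k_1\le\dots\le k_n$, joined by $n+1$ kernels $p$. Its second moment is the integral of the product of the squared kernels, and each insertion is integrated against a measure that is at most $Cm^{-2}\hat\mu$.

One of the $n+1$ kernels has $\tau\ge t/(n+1)$. We bound its square by $C(n+1)$. We integrate each of the other squared kernels in the variable nearer to that one, which gives $C\tau^{-1/2}$ by Lemma \ref{L-heat}. The $n$ differences of layer indices along these other kernels determine the $k_i$, and their sum is at most $tm^2$. So for every $\theta>0$, the total second moment at order $n$ is at most
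\begin{multline*}
C(n+1)^2e^{\theta t}\Big(C\sum_{j\ge0}\frac{e^{-\theta j/m^2}}{m\sqrt{j+1}}\Big)^n\\
\le C(n+1)^2e^{\theta t}\big(C'(\theta^{-1/2}+m^{-1})\big)^n.
\end{multline*}
For large fixed $\theta$ this is summable in $n$, uniformly in large $m$. The same geometric bound, together with $\sup_{k,y}\E Y_k(y)^2<\infty$ for fixed $m$, shows that the remainder after $n$ substitutions tends to zero. So $Y_N(x)$ is the sum of its expansion, and it suffices to treat each order separately.

Fix $n$ and a small $\delta>0$. By the same estimate, terms in which some kernel has $\tau<\delta$ have total second moment $O(\delta^{1/2}+m^{-1})$. In the remaining terms all kernels are bounded. Those with an insertion of some $w_k-\E w_k$ then have total second moment $O(1/m)$.

What is left is an $n$-fold Wiener integral with respect to $\xi$ over distinct layers. By Lemma \ref{L-heat}, its integrand converges boundedly and almost everywhere to the $n$-th integrand in \eqref{chaos}, restricted to time gaps larger than $\delta$. Let $m\to\infty$ and then $\delta\to0$. \qed

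\appendix
\section{Whittaker functions}

For $\la\in\C^n$ and $y\in\R^n$, the Whittaker function is defined by $\psi_{\la_1}(y)=e^{-\la_1y}$ and
\begin{equation}\label{psi}
\psi_{\la_1,\dots,\la_{n+1}}(y)=\int_{\R^n}e^{-\la_{n+1}(\Sigma y-\Sigma z)}\prod_{j=1}^n\exp\big(-e^{z_j-y_j}-e^{y_{j+1}-z_j}\big)\psi_{\la_1,\dots,\la_n}(z)\,\dd z.
\end{equation}
This is $\Psi_\la(e^y)$ in \cite{OSZ} and $\psi_{-\la}(y)$ in \cite{OC}. The definition gives $|\psi_\la|\le\psi_{\re\la}$ and, for a scalar $c$,
\begin{equation}\label{sym}
\begin{gathered}
\psi_\la(y_1+c,\dots,y_n+c)=e^{-c\Sigma\la}\psi_\la(y),\qquad
\psi_{\la+(c,\dots,c)}(y)=e^{-c\Sigma y}\psi_\la(y),\\
\psi_{-\la}(y)=\psi_\la(-y_n,\dots,-y_1).
\end{gathered}
\end{equation}

\subsection*{Heat kernel}
The $\psi_\la$ are eigenfunctions of $\frac12\Delta-V$ with eigenvalues $\frac12\la\cdot\la$. By the Plancherel theorem for the Toda chain \cite{STS,KL} (see also \cite{OC}), the transition density of Brownian motion killed at rate $V$ is
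\begin{equation}\label{heat}
K_x(y,z)=\int_{(c+\ii\R)^n}e^{\frac x2\la\cdot\la}\,\psi_\la(y)\psi_{-\la}(z)\,\mathsf s_n(\la)\,\dd\la.
\end{equation}
This is usually stated with $c=0$. Any real $c$ is allowed, by \eqref{sym} and a shift of the Gaussian integral over $\Sigma\la$.

\subsection*{Baxter operators}
By \cite{GLO},
\begin{equation}\label{Baxter}
\begin{aligned}
\int\psi_\la(y)D(y,z)\,\dd y&=\prod_i\Gamma(b+\la_i)\,\psi_\la(z),&&\re(b+\la_i)>0,\\
\int\psi_\la(y)U(y,z)\,\dd y&=\prod_i\Gamma(b-\la_i)\,\psi_\la(z),&&\re(b-\la_i)>0.
\end{aligned}
\end{equation}

\subsection*{Two identities of Stade}
These are from \cite{St1,St2}; they are proved in the present notation in \cite{OSZ}. For $\zeta>0$ and $\re(\la_i-\mu_j)>0$,
\begin{equation}\label{Stade}
\int\psi_{-\la}(y)\exp(-\zeta e^{y_1})\psi_\mu(y)\,\dd y=\zeta^{\Sigma\mu-\Sigma\la}\prod_{i,j}\Gamma(\la_i-\mu_j).
\end{equation}
For odd $n$, $\re(u+\la_i)>0$, and $\re(\la_i+\la_j)>0$ when $i<j$,
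\begin{equation}\label{BF}
\int e^{-u(y_1-y_2+\dots+y_n)}\exp(-e^{-y_n})\,\psi_\la(y)\,\dd y=W_u(\la).
\end{equation}

\subsection*{A bound}
For all $\eta,p>0$,
\begin{equation}\label{psibound}
\psi_0(y)\le Ce^{\eta(y_1-y_n)}\chi(y)^p.
\end{equation}
We prove this by induction on $n$. Insert $\psi_0(z)\le Ce^{\eta(z_1-z_n)}$ into \eqref{psi}. The integral factorizes. With $g=y_j-y_{j+1}$ and $\theta\in\{0,\pm\eta\}$, the $j$-th factor satisfies
\[
\int_\R e^{\theta z}\exp\big(-e^{z-y_j}-e^{y_{j+1}-z}\big)\dd z\le Ce^{\theta(y_j+y_{j+1})/2}\,e^{\eta g}(1+e^{-g})^{-p},
\]
by the asymptotics of the modified Bessel function at $0$ and $\infty$. For $n\ge2$ we also have $e^{y_2-y_n}\le e^{y_1-y_{n+1}}/\chi(y)$. This gives \eqref{psibound} in dimension $n+1$, with $2\eta$ and $p-\eta/2$ in place of $\eta$ and $p$.

\begin{thebibliography}{99}
\bibitem{AKQ} T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension $1+1$, Ann. Probab. 42 (2014).
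\bibitem{ACQ} G. Amir, I. Corwin, J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions, Comm. Pure Appl. Math. 64 (2011).
\bibitem{BLL} J. Baik, Y. Liao, Z. Liu, Periodic KPZ fixed point with general initial conditions, arXiv:2603.01964.
\bibitem{BL} J. Baik, Z. Liu, Fluctuations of TASEP on a ring in relaxation time scale, Comm. Pure Appl. Math. 71 (2018).
\bibitem{Bar} G. Barraquand, Integral formulas for two-layer Schur and Whittaker processes, preprint (2024).
\bibitem{BBC} G. Barraquand, A. Borodin, I. Corwin, Half-space Macdonald processes, Forum Math. Pi 8 (2020).
\bibitem{BCY} G. Barraquand, I. Corwin, Z. Yang, Stationary measures for integrable polymers on a strip, Invent. Math. 237 (2024).
\bibitem{BLD1} G. Barraquand, P. Le Doussal, Steady state of the KPZ equation on an interval and Liouville quantum mechanics, Europhys. Lett. 137 (2022).
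\bibitem{BLD2} G. Barraquand, P. Le Doussal, Large time cumulants of the KPZ equation on an interval, arXiv:2504.18292.
\bibitem{BKWW} W. Bryc, A. Kuznetsov, Y. Wang, J. Weso{\l}owski, Markov processes related to the stationary measure for the open KPZ equation, Probab. Theory Related Fields 185 (2023).
\bibitem{CK} I. Corwin, A. Knizel, Stationary measure for the open KPZ equation, Comm. Pure Appl. Math. 77 (2024).
\bibitem{CS} I. Corwin, H. Shen, Open ASEP in the weakly asymmetric regime, Comm. Pure Appl. Math. 71 (2018).
\bibitem{DGR} A. Dunlap, Y. Gu, T. Rosati, Invariant measures for the open KPZ equation: an analytic perspective, arXiv:2512.03328.
\bibitem{GKLO} A. Gerasimov, S. Kharchev, D. Lebedev, S. Oblezin, On a Gauss--Givental representation of quantum Toda chain wave function, Int. Math. Res. Not. (2006).
\bibitem{GLO} A. Gerasimov, D. Lebedev, S. Oblezin, Baxter operator and Archimedean Hecke algebra, Comm. Math. Phys. 284 (2008).
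\bibitem{IMS} T. Imamura, M. Mucciconi, T. Sasamoto, Solvable models in the KPZ class: approach through periodic and free boundary Schur measures, arXiv:2204.08420.
\bibitem{KL} S. Kharchev, D. Lebedev, Integral representations for the eigenfunctions of quantum open and periodic Toda chains from the QISM formalism, J. Phys. A 34 (2001).
\bibitem{NZ} V.-L. Nguyen, N. Zygouras, Variants of geometric RSK, geometric PNG, and the multipoint distribution of the log-gamma polymer, Int. Math. Res. Not. (2017).
\bibitem{Nica} M. Nica, Intermediate disorder limits for multi-layer semi-discrete directed polymers, Electron. J. Probab. 26 (2021).
\bibitem{OC} N. O'Connell, Directed polymers and the quantum Toda lattice, Ann. Probab. 40 (2012).
\bibitem{OSZ} N. O'Connell, T. Sepp\"al\"ainen, N. Zygouras, Geometric RSK correspondence, Whittaker functions and symmetrized random polymers, Invent. Math. 197 (2014).
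\bibitem{OY} N. O'Connell, M. Yor, Brownian analogues of Burke's theorem, Stochastic Process. Appl. 96 (2001).
\bibitem{Par} S. Parekh, The KPZ limit of ASEP with boundary, Comm. Math. Phys. 365 (2019).
\bibitem{Pro} S. Prolhac, Finite-time fluctuations for the totally asymmetric exclusion process, Phys. Rev. Lett. 116 (2016).
\bibitem{SS} T. Sasamoto, H. Spohn, One-dimensional Kardar--Parisi--Zhang equation: an exact solution and its universality, Phys. Rev. Lett. 104 (2010).
\bibitem{SY} D. Schmid, Z. Yang, Stationary measures of the open KPZ equation: a short proof, arXiv:2610.37618.
\bibitem{STS} M. Semenov-Tian-Shansky, Quantization of open Toda lattices, in Dynamical Systems VII, Encyclopaedia Math. Sci. 16, Springer, 1994.
\bibitem{St1} E. Stade, Mellin transforms of $GL(n,\R)$ Whittaker functions, Amer. J. Math. 123 (2001).
\bibitem{St2} E. Stade, Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals, Israel J. Math. 127 (2002).
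\end{thebibliography}

\end{document}
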